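# Expanding Ricci solitons with cocompact isometry group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lafuente and Thompson reduced invariant expanding Ricci solitons on twisted principal bundles with nilpotent fibre to the twisted harmonic-Einstein equations, under three hypotheses on the monodromy and the soliton field. We remove all three. We also remove the bundle: every expanding Ricci soliton whose isometry group acts cocompactly comes from a solution of these equations on a closed orbifold. The group may be disconnected and non-unimodular, and nothing is assumed about its orbits. If a connected group acts cocompactly, the soliton is the product of a solvsoliton and a compact Einstein manifold.

## 1. Introduction

Riemannian manifolds are assumed connected and complete. We call $(M,g)$ an *expanding soliton* if it has a *soliton field* $X$, meaning
$$\operatorname{Ric}+\tfrac12\mathcal L_Xg=-g .$$
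This differs from the normalisation of [LT] by a scaling. Two soliton fields differ by a Killing field.

### The model

Let $N$ be a simply connected nilpotent Lie group, possibly trivial, and let $\mathcal M$ be the symmetric space of inner products on its Lie algebra $\mathfrak n$. We identify $T_h\mathcal M$ with the $h$-symmetric endomorphisms $L$. The geodesic with velocity $L$ is $h(e^{2tL}\cdot,\cdot)$, and $g_{\rm sym}(L,L)=\operatorname{tr}L^2$.

Let $\operatorname{Ric}_h$ be the Ricci endomorphism of the left-invariant metric $h$. For $D\in\operatorname{Der}(\mathfrak n)$ put
$$\mathcal Y_D=\{h\in\mathcal M:\operatorname{Ric}_h=D-\mathrm{Id}\}.$$
Its points are nilsolitons. If $\mathcal Y_D\neq\emptyset$, then $D$ is positive definite, and $\mathcal Y_D$ is a totally geodesic orbit of the centraliser $\operatorname{Aut}(N)^D$ whose tangent vectors are derivations [LT, Appendix A]. For $N\ne1$ we have $\mathcal Y_D=\mathbb R\times\mathsf G/\mathsf K$, where $\mathsf G/\mathsf K$ is the fixed-volume slice used in [LT].

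A *harmonic-Einstein pair* $(P,h)$ consists of a Riemannian manifold $(P,g_P)$ and a harmonic map $h:P\to\mathcal Y_D$ such that
$$\operatorname{Ric}_P=-g_P+h^*g_{\rm sym}.$$
It is *equivariant* under a group $\Gamma$ acting isometrically on $P$ if $h(\gamma p)=\rho(\gamma)\cdot h(p)$ for a homomorphism $\rho:\Gamma\to\operatorname{Aut}(N)^D$. For $P=\tilde B$ and $\Gamma=\pi_1(B)$, these are the twisted harmonic-Einstein equations on $B$. Define
$$M(P,h)=(P\times N,\ g_P+h_p),\qquad v=\sqrt{\det h},\qquad X_h=\nabla\log v-X_D,$$
where $X_D$ generates the automorphisms $e^{tD}$ of $N$. Then $X_h$ is a soliton field on $M(P,h)$; see §2.

### Previous results

Lafuente and Thompson [LT, Theorem A], extending Lott's work on abelian $N$ [Lo], consider an invariant expanding soliton on a twisted principal $N$-bundle over a closed manifold $B$. They assume that it is *affine*, which means:

1. the twisting homomorphism satisfies $|\det\rho|=1$;
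2. the flow of $X$ maps fibres to fibres by affine maps;
3. the induced vector field on $B$ is a gradient.

They prove that such solitons correspond to solutions of the twisted harmonic-Einstein equations with target $\mathsf G/\mathsf K$.

Without a given bundle, the structure theorems I know of concern connected groups, and either Einstein or homogeneous metrics. Böhm and Lafuente [BL2] proved the Alekseevskii conjecture and deduced that homogeneous expanding solitons are solvsolitons. In [BL3] they proved that a negative Einstein manifold with a proper cocompact isometric action of a connected unimodular group is the product of a homogeneous space and a compact manifold. Martinez Wagner [MW] recently removed unimodularity.

### New results

**Theorem 1.** *Suppose that the isometry group of $(M,g)$ acts cocompactly. Then $(M,g)$ is an expanding soliton if and only if it is isometric to $M(P,h)$ for a harmonic-Einstein pair that is equivariant under a discrete group $\Gamma$ acting properly and cocompactly on $P$.*

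*The pair can be chosen so that $P=\mathbb R^k\times P'$ isometrically and the orbits of the identity component $\operatorname{Isom}_0(M)$ are the submanifolds $\mathbb R^k\times\{p'\}\times N$. Each orbit is a simply connected solvsoliton.*

The group $\Gamma$ may have finite stabilisers, so $P/\Gamma$ is a closed orbifold. When a bundle is given in advance, the reduction takes place on that same bundle.

**Theorem 2.** *Let $M\to B$ be a twisted principal $N$-bundle over a closed manifold, with arbitrary twisting homomorphism $\rho$. Let $g$ be an invariant metric and $X$ any soliton field for $g$. Then $M$ is isomorphic to $\tilde B\times_\rho N$ in such a way that $g$ lifts to the metric of $M(\tilde B,h)$ for a $\rho$-equivariant harmonic-Einstein pair, and $X-X_h$ is a Killing field on $M$. Conversely, every such pair gives an invariant soliton on $\tilde B\times_\rho N$.*

*If $|\det\rho|=1$, then $v$ is constant and $(M,g,X_h)$ is affine.*

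Thus, given (1), conditions (2) and (3) always hold after adding a Killing field to $X$. Dropping (1) enlarges the target by a line. This enlargement is necessary: §7 constructs solitons over every closed Riemann surface of genus at least two that are not locally isometric to any affine soliton.

**Corollary 3.** *(a) An expanding soliton with a cocompact isometric action of a connected Lie group is the Riemannian product of a simply connected solvsoliton and a compact manifold with $\operatorname{Ric}=-g$.*

*(b) Suppose that $\operatorname{Ric}=-g$ and that $\operatorname{Isom}(M)$ is cocompact and not discrete. Then there is a harmonic-Einstein pair $(P'',h'')$, with $\det h''$ constant and $\operatorname{Isom}M(P'',h'')$ cocompact, such that*
$$M=\mathbb R\times P''\times N,\qquad g=dt^2+g_{P''}+h''\big(e^{2tD/\sqrt{\operatorname{tr}D}}\cdot,\cdot\big).$$

Part (a) extends both the splitting theorem of [MW] and the classification of homogeneous expanders. Neither is used in the proof. Part (b) is a converse to the Einstein extension construction of [LT, §7].

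**Sources of ideas.** We use Perelman's variation formula [P] and Lauret's curvature estimate [La1]. From [BL2] we take the weighted orbit volume, the modified Helmholtz decomposition, and the use of the scalar curvature of the orbits. Combining Perelman's and Lauret's formulas into a square follows [LT, §6]. The commutation relations and one-forms in §5 appear in [MW] for Einstein metrics and connected groups. The main new step is to work with a weight that transforms by the modular character and is stationary for the soliton field.

## 2. Preliminaries

### Algebraic facts

**(A1)** Let $\mathfrak g$ be a real Lie algebra with radical $\mathfrak r$ and nilradical $\mathfrak n$. Derivations of $\mathfrak g$ map $\mathfrak r$ into $\mathfrak n$, and $\operatorname{Aut}(\mathfrak g)$ has finitely many components. Hence $\mathfrak g/\mathfrak n$ is reductive, and $\operatorname{Aut}(\mathfrak g)$ acts on its centre through a finite group. On $\mathfrak g/\mathfrak n$, derivations of $\mathfrak g$ have trace zero and automorphisms have determinant $\pm1$.

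The next statement is our input from geometric invariant theory. It is due to Lauret [La1] and Böhm–Lafuente [BL1], [BL2, Appendix D]; see also [BL3, §3] and [LT, Appendix A].

**(A2)** A nilpotent Lie algebra $\mathfrak n$ has an $\operatorname{Aut}(\mathfrak n)$-invariant flag $0\subsetneq\mathfrak n_1\subsetneq\dots\subsetneq\mathfrak n_r=\mathfrak n$ and constants $c_i>0$ with the following property. For any inner product $h$, let $\Pi_i$ be the orthogonal projection onto $\mathfrak n_i$, and put $\beta_h=\sum c_i\Pi_i$. Then:

- $\operatorname{tr}\beta_h^2=\operatorname{tr}\beta_h$;
- $\operatorname{tr}(\beta_hE)=\operatorname{tr}E$ for every $E\in\operatorname{Der}(\mathfrak n)$;
- $\operatorname{tr}(\operatorname{Ric}_h\beta_h)\ge0$, with equality if and only if $\beta_h\in\operatorname{Der}(\mathfrak n)$.

In those references $\beta_h$ is written $\beta^+$, and the flag is the one stabilised by the parabolic group $\mathsf Q_\beta$. For abelian $\mathfrak n$, $\beta_h=\mathrm{Id}$.

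### Functions on $\mathcal M$

Let $E\in\operatorname{End}(\mathfrak n)$ be diagonalisable over $\mathbb R$. The inner products making $E$ symmetric form a totally geodesic submanifold $\mathcal M_E$. On it, the function
$$\ell_E(h)=\sum_\lambda\lambda\log\sqrt{\det h|_{\ker(E-\lambda)}}$$
is affine along geodesics, with $d\ell_E(L)=\operatorname{tr}(EL)$.

Take $L=\operatorname{diag}(l_i)$ in an $h$-orthonormal basis with structure constants $\mu_{ij}^k$, and let $h_t$ be the corresponding geodesic. For any $E\in\operatorname{End}(\mathfrak n)$,
$$-\operatorname{scal}(h_t)=\tfrac14\sum(\mu_{ij}^k)^2e^{2t(l_k-l_i-l_j)},\qquad |E|^2_{h_t}=\sum E_{ij}^2e^{2t(l_i-l_j)}.$$
So $-\frac12\operatorname{scal}$ is convex, and its differential is $L\mapsto\operatorname{tr}(\operatorname{Ric}_hL)$. The Hessian of $h\mapsto|E|_h^2$ in the direction $L$ is $4|[L,E]|^2$.

### Curvature of the model

Let $h:P\to\mathcal M$ be any smooth map. Its differential is $L=\frac12h^{-1}dh$, and its tension field is $\operatorname{div}L$. Write $\operatorname{Ric}_F=\operatorname{Ric}+\operatorname{Hess}F$. For $F=f+\log v$ with $f\in C^\infty(P)$, O'Neill's formulas [LT, §2.4] for $g_P+h_p$ give
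$$\begin{aligned}
\operatorname{Ric}_F|_{\mathfrak n}&=\operatorname{Ric}_h-\operatorname{div}L+L_{\nabla f},\\
\operatorname{Ric}_F|_{TP}&=\operatorname{Ric}_P-h^*g_{\rm sym}+\operatorname{Hess}f.
\end{aligned}\tag{1}$$
The mixed term on $U\in\mathfrak n$ and $\xi\in TP$ is, up to sign, $\operatorname{tr}(\operatorname{ad}U\circ L_\xi)$. It vanishes when $L_\xi$ is a derivation, because derivations preserve the lower central series.

For a harmonic-Einstein pair, taking $f=0$ gives $\operatorname{Ric}_{\log v}+g=\frac12\mathcal L_{X_D}g$. Thus $X_h$ is a soliton field. If the pair is $\Gamma$-equivariant, then $N\rtimes\Gamma$ acts isometrically and $\Gamma$ preserves $X_h$. This proves the converse directions of Theorems 1 and 2.

Since $\log v$ is harmonic on $P$, tracing the soliton equation gives
$$\operatorname{scal}=-\dim M+\operatorname{tr}D-|\nabla\log v|^2.\tag{2}$$

## 3. Integration on the orbit space

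Let $G\subset\operatorname{Isom}(M)$ be a closed subgroup acting cocompactly. We regard $\mathfrak g$ as a Lie algebra of Killing fields, with $\operatorname{Ad}\varphi=\varphi_*$. Put $\chi(\varphi)=|\det\operatorname{Ad}\varphi|$.

Fix a right Haar measure $d\varphi$. For a compactly supported function $w$ on $M$, the function $\bar w(p)=\int_Gw(\varphi p)\,d\varphi$ is invariant. Choose $c\in C_c^\infty(M)$ with $c\ge0$ and $\bar c=1$.

A *weight* is a function $F\in C^\infty(M)$ with $F\circ\varphi=F-\log\chi(\varphi)$ for all $\varphi\in G$. One weight is given by
$$e^{-F_0(p)}=\int_G\chi(\varphi)^{-1}c(\varphi p)\,d\varphi.$$
For a weight $F$, write
$$d\mu=e^{-F}d\mathrm{vol},\qquad \operatorname{div}_FY=\operatorname{div}Y-YF,\qquad\Delta_F=\operatorname{div}_F\nabla.$$
For invariant $u$, set $I(u)=\int uc\,d\mu$. We add a constant to $F$ so that $I(1)=1$.

We have $\varphi^*\mu=\chi(\varphi)\mu$, and inversion takes $d\varphi$ to $\chi^{-1}d\varphi$. Inserting $1=\bar c$ and applying Fubini's theorem therefore gives
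$$\int_Mw\,d\mu=I(\bar w).\tag{3}$$

We say that a vector field $Y$ *normalises* $G$ if $\varphi_*Y-Y\in\mathfrak g$ for all $\varphi\in G$. Then $\operatorname{ad}Y=[Y,\cdot\,]$ is a derivation of $\mathfrak g$. Let $\delta_Y$ be its trace.

**Lemma 4.** *If $Y$ normalises $G$, then $Y$ is complete and its flow $\eta_t$ normalises $G$. The function $\operatorname{div}_FY$ is invariant, and for every smooth invariant $u$,*
$$I\big(Yu+u(\operatorname{div}_FY+\delta_Y)\big)=0.$$
*In particular, $I(\operatorname{div}_FW)=0$ for every invariant vector field $W$.*

*Proof.* The tensor $\mathcal L_Yg$ is invariant, hence bounded. Along unit-speed geodesics $\sigma$ from a fixed point, $|\langle Y,\sigma'(s)\rangle|\le C(1+s)$. So distance grows at most exponentially along integral curves, and $Y$ is complete.

Fix $\varphi\in G$ and put $U=\varphi_*Y-Y$. The isotopy $\eta_t\varphi\eta_t^{-1}\varphi^{-1}$ is generated by $-(\eta_t)_*U=-e^{-t\operatorname{ad}Y}U\in\mathfrak g$, so it lies in $G$. Thus $\eta_t$ normalises $G$. Also
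$$UF=\operatorname{tr}\operatorname{ad}U=\delta_{\varphi_*Y}-\delta_Y=0.$$
Hence $\operatorname{div}_FU=0$, and $\operatorname{div}_FY$ is invariant.

Conjugation by $\eta_t$ has Jacobian $e^{-t\delta_Y}$ on $G$. Therefore $\overline{w\circ\eta_t}=e^{t\delta_Y}\,\bar w\circ\eta_t$, and so $\overline{Yw}=Y\bar w+\delta_Y\bar w$. Take $w=uc$ and apply (3) to the identity $\int\operatorname{div}_F(wY)\,d\mu=0$. ∎

**Lemma 5.** *If $X$ normalises $G$, there is a weight $F$ such that $Y=X-\nabla F$ satisfies*
$$I(Yu)=0\ \text{ for all smooth invariant }u,\qquad \operatorname{div}_FY=-\delta_Y.\tag{4}$$

*Proof.* The field $X^\natural=\int_G\varphi^*(cX)\,d\varphi$ is invariant, and $X-X^\natural$ is tangent to the orbits. Put $W=X^\natural-\nabla F_0$, and let $I_0$ be the integral defined by $F_0$.

Consider the Hilbert space of invariant $H^1_{\rm loc}$ functions, with squared norm $I_0(|\nabla w|^2+w^2)$. By cocompactness this norm controls the $H^1$ norm on every ball, so Rellich's theorem applies. The form
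$$a(w,u)=I_0\big(\langle\nabla w+wW,\nabla u\rangle\big)$$
is therefore coercive up to a compact perturbation, and defines a Fredholm operator of index zero. Since $a(\cdot,1)=0$, there is $w\neq0$ with $a(w,\cdot)=0$.

Testing with $u=\bar\zeta$ for $\zeta\in C_c^\infty(M)$ and using (3) gives
$$\mathcal Aw:=\operatorname{div}_{F_0}(\nabla w+wW)=0.$$
So $w$ is smooth. By Kato's inequality, $\mathcal A|w|$ is a nonnegative invariant distribution. Its pairing with $c$ is $-a(|w|,1)=0$, so it vanishes. Harnack's inequality then gives $|w|>0$.

Set $F=F_0-\log|w|$, up to a constant. Then $\operatorname{div}_F(X^\natural-\nabla F)=0$. For invariant $u$ this gives $Yu=\operatorname{div}_F\big(u(X^\natural-\nabla F)\big)$, and hence $I(Yu)=0$. The second identity follows from Lemma 4 with $u=\operatorname{div}_FY+\delta_Y$. ∎

**Lemma 6.** *In Lemma 5, suppose that $X$ is a soliton field. Then the invariant tensor $S=\operatorname{Ric}_F+g=-\frac12\mathcal L_Yg$ satisfies $I(|S|^2)=I(\operatorname{tr}S)$.*

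*Proof.* Let $R_F=\operatorname{scal}+2\Delta F-|\nabla F|^2$, an invariant function. For a variation $\dot g=k$, $\dot F=\frac12\operatorname{tr}k+\text{const}$, the pointwise form of Perelman's formula [P, §1] is
$$\dot R_F=-\langle\operatorname{Ric}_F,k\rangle+\operatorname{div}_F\operatorname{div}_Fk,$$
where $\operatorname{div}_Fk=\operatorname{div}k-k(\nabla F,\cdot)$. By (4), the family $(\eta_t^*g,F\circ\eta_t)$ is such a variation, with $k=-2S$ and $\dot R_F=YR_F$. Applying $I$ gives $I(\langle S-g,S\rangle)=0$. ∎

## 4. Soliton fields that normalise the group

The *nilradical* of $G$ is the connected subgroup corresponding to the nilradical of $\mathfrak g$. It is closed and normal.

**Proposition 7.** *Let $G\subset\operatorname{Isom}(M)$ be closed and cocompact, with nilradical $N$. Suppose that some soliton field normalises $G$.*

*Then $N$ is simply connected and acts freely, and the distribution orthogonal to its orbits is integrable. For any leaf $P$, the orbit metrics define a harmonic-Einstein pair $(P,h)$, and $(p,x)\mapsto x\cdot p$ is an isometry $M(P,h)\to M$.*

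*Moreover, $G=N\rtimes Q$, where $Q$ is the stabiliser of $P$, and the pair is $Q$-equivariant with $\rho=\operatorname{Ad}|_{\mathfrak n}$. The soliton field $X_G:=X_h$ is $Q$-invariant and satisfies*
$$\varphi_*X_G-X_G\in\mathfrak n\quad(\varphi\in G),\qquad [X_G,U]=DU\quad(U\in\mathfrak n).\tag{5}$$

*Proof.* Take $F$, $Y$ and $S$ as in Lemmas 5 and 6.

**Step 1: two pointwise identities.** The stabilisers in $N$ are compact, so they lie in the maximal compact subgroup $T$ of $N$, a central torus. Since $T$ acts effectively, the open $G$-invariant set $M^\circ$ on which $N$ acts locally freely has full measure.

On $M^\circ$, let $\mathcal V$ be the tangent distribution of the $N$-orbits and put $\mathcal H=\mathcal V^\perp$. Evaluation at $p$ identifies $\mathfrak n$ with $\mathcal V_p$ and defines an inner product $h_p$. Regard the operators $\Pi_i$ and $\beta=\beta_{h_p}$ of (A2) as $G$-invariant tensors on $M^\circ$, vanishing on $\mathcal H$.

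Let $v_i$ be the $h_p$-volume of a fixed basis of $\mathfrak n_i$, and set $b=\sum c_i\log v_i$. For $\alpha\in\operatorname{Aut}(\mathfrak n)$ we have
$$\prod_i\big|\det\alpha|_{\mathfrak n_i}\big|^{c_i}=|\det\alpha|.$$
Indeed, these two positive characters have the same differential by (A2), and $\operatorname{Aut}(\mathfrak n)$ has finitely many components. With (A1) this gives $b\circ\varphi=b-\log\chi(\varphi)$. So $u=b-F$ is invariant, and $u\to-\infty$ at every point of $M\setminus M^\circ$.

For $U,U'\in\mathfrak n$,
$$Y\big(h(U,U')\big)=-2S(U,U')+h([Y,U],U')+h(U,[Y,U']).\tag{6}$$
By (A2) and (A1), it follows that $Yb=-\langle S,\beta\rangle+\delta_Y$. By (4), $YF=-\operatorname{tr}S+\delta_Y$. Therefore
$$Yu=\operatorname{tr}S-\langle S,\beta\rangle.\tag{7}$$

The orbits of the nilpotent ideal $\mathfrak n_i$ have mean curvature vector $-\nabla\log v_i$. Let $s_i$ be their scalar curvature, and let $\{e_a\}$ be an orthonormal frame of $\ker\Pi_i$ adapted to $\mathcal V\oplus\mathcal H$. Tracing O'Neill's vertical Ricci formula [Be, 9.36] gives
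$$\Delta\log v_i=-\operatorname{tr}(\Pi_i\operatorname{Ric})+s_i+\tfrac14\sum_{a,a'}|\Pi_i[e_a,e_{a'}]|^2.$$
The same formula holds inside an $N$-orbit, on which $v_i$ is constant. Subtracting the two gives
$$\Delta\log v_i=-\operatorname{tr}(\Pi_i\operatorname{Ric})+\operatorname{tr}(\Pi_i\operatorname{Ric}_h)+\mathcal E_i,$$
where $\mathcal E_i\ge0$ is the sum of the terms $\frac14|\Pi_i[e_a,e_{a'}]|^2$ in which $e_a$ or $e_{a'}$ lies in $\mathcal H$.

Since $\nabla F$ commutes with $\mathfrak n$, we also have $\langle\nabla F,\nabla\log v_i\rangle=\operatorname{tr}(\Pi_i\operatorname{Hess}F)$. Hence
$$\Delta_Fb=\operatorname{tr}\beta-\langle S,\beta\rangle+\mathcal E,\qquad \mathcal E:=\operatorname{tr}(\operatorname{Ric}_h\beta)+\sum c_i\mathcal E_i\ \ge0.\tag{8}$$

**Step 2: $S=\beta$ and $\mathcal E=0$.** Choose a smooth convex function $\theta$ with $\theta=0$ on $(-\infty,0]$ and $\theta'=1$ on $[1,\infty)$. Then $\theta(u+j)$ and $\theta'(u+j)\nabla b$ extend by zero to smooth invariant objects on $M$.

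By (4), $I(\theta'(u+j)Yu)=0$. The right side of (7) is bounded, so letting $j\to\infty$ gives
$$I(\operatorname{tr}S)=I(\langle S,\beta\rangle).$$
Next, $\langle\nabla u,\nabla b\rangle\ge-\frac14|\nabla F|^2$. Lemma 4, applied to $\theta'(u+j)\nabla b$, gives
$$I\big(\theta'(u+j)\Delta_Fb\big)\le\tfrac14I\big(\theta''(u+j)|\nabla F|^2\big).$$
The right side tends to zero by dominated convergence. By (8) and monotone convergence,
$$I(\mathcal E)\le I(\langle S,\beta\rangle)-\operatorname{tr}\beta.$$
Combining these facts with Lemma 6 and $|\beta|^2=\operatorname{tr}\beta$, we obtain
$$I(|S-\beta|^2)=\operatorname{tr}\beta-I(\langle S,\beta\rangle)\le-I(\mathcal E).$$
Thus $S=\beta$ and $\mathcal E=0$ on $M^\circ$.

**Step 3: the global product.** Suppose that $T\neq1$. Both $G$ and the flow $\eta_t$ of $Y$ normalise $T$, and $\operatorname{Aut}(T)=GL(\dim T,\mathbb Z)$. So the volume $v_T$ of a basis of $\mathfrak t$ is $G$-invariant, and $[Y,\mathfrak t]=0$. A maximum point of $v_T$ lies in $M^\circ$. At such a point (6) gives
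$$0=Y\log v_T=-\operatorname{tr}(\Pi_{\mathfrak t}\beta)<0,$$
where $\Pi_{\mathfrak t}$ is the orthogonal projection onto $\mathfrak t$. This contradiction shows that $T=1$. Hence $N$ is simply connected and acts freely, and $M^\circ=M$. Since $\mathcal E_r=0$, the distribution $\mathcal H$ is integrable.

The flow $\eta_t$ permutes the $N$-orbits, and $\mathcal L_Yg=-2\beta$. It therefore preserves $\mathcal H$ and the lengths of horizontal curves. It also contracts the intrinsic distance $d^{\mathcal V}$ of the orbits: for some $\varepsilon>0$,
$$d^{\mathcal V}(\eta_tp,\eta_tq)\le e^{-\varepsilon t}d^{\mathcal V}(p,q)\qquad(t\ge0).\tag{9}$$

Suppose that a horizontal curve of length $l$ joins two points $p,q$ of one orbit. Then $d(\eta_{-t}p,\eta_{-t}q)\le l$ for all $t$. Cocompactness of $G$ and properness of the $N$-action bound $d^{\mathcal V}(\eta_{-t}p,\eta_{-t}q)$ independently of $t$. By (9), $p=q$.

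So each leaf $P$ meets each orbit exactly once, and $M=P\times N$ with $g=g_P+h_p$. The group $G$ permutes the leaves, and $N$ does so simply transitively. Hence $G=N\rtimes Q$, and $Q$ acts cocompactly on $P$.

Vector fields lifted from $P$ commute with $\mathfrak n$. The mixed terms in $\mathcal E_i=0$ thus say that derivatives of sections of the subbundle $p\mapsto\mathfrak n_i^{\perp_{h_p}}$ of $P\times\mathfrak n$ remain in that subbundle. These subspaces are therefore constant. So $\beta_{h_p}=:D$ is constant on $P$, and it is a derivation by the equality case of (A2).

For $\varphi\in Q$, the automorphism $\operatorname{Ad}\varphi|_{\mathfrak n}$ is an isometry from $h_p$ to $h_{\varphi p}$. It therefore commutes with $D$.

**Step 4: the equations.** Put $f=F-\log v$, which is invariant by (A1). By (1), the identity $S=\beta$ gives
$$\begin{aligned}
\operatorname{div}L-L_{\nabla f}&=\operatorname{Ric}_h+\mathrm{Id}-D,\\
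\Theta:=\operatorname{Ric}_P-h^*g_{\rm sym}&=-g_P-\operatorname{Hess}f.
\end{aligned}\tag{10}$$
The map $h$ takes values in $\mathcal M_D$. There the function $\Phi=-\frac12\operatorname{scal}+\log v-\ell_D$ is convex, with $d\Phi(L)=\operatorname{tr}((\operatorname{Ric}_h+\mathrm{Id}-D)L)$. Hence, on $P$,
$$\Delta(\Phi\circ h)-\langle\nabla f,\nabla(\Phi\circ h)\rangle\ge|\operatorname{Ric}_h+\mathrm{Id}-D|^2.$$
Since $\ell_D\circ h=b+\text{const}$, the function $\Phi\circ h$ is $Q$-invariant and attains its maximum. By the strong maximum principle it is constant. So $h$ takes values in $\mathcal Y_D$, and $\operatorname{div}L=L_{\nabla f}$.

This last equation and the contracted Bianchi identity give
$$\operatorname{div}\Theta=\tfrac12d\operatorname{tr}\Theta-h^*g_{\rm sym}(\nabla f,\cdot).$$
On the other hand, (10) gives $d\operatorname{tr}\Theta=-d\Delta f$ and $\operatorname{div}\Theta=-d\Delta f-\operatorname{Ric}_P(\nabla f,\cdot)$. Comparing,
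$$\tfrac12d\Delta f=-\Theta(\nabla f,\cdot)=df+\tfrac12d|\nabla f|^2.$$
So $\Delta f-|\nabla f|^2-2f$ is constant. Evaluating at a maximum and at a minimum of $f$ gives $\max f\le\min f$. Thus $f$ is constant and $(P,h)$ is harmonic-Einstein.

Finally, $\nabla\log v$ is $G$-invariant and $X_D$ is $Q$-invariant. Since $X_D$ generates the automorphisms $e^{tD}$, we have $x_*X_D-X_D\in\mathfrak n$ for $x\in N$, and $[X_D,U]=-DU$. This proves (5). ∎

If $G=\operatorname{Isom}(M)$ is cocompact, then every soliton field $X$ normalises $G$, because $\varphi_*X-X$ is Killing. Write $N_G$ for the nilradical of this group. By (5):

**(∗)** *The soliton field $X_G$ normalises every closed subgroup of $\operatorname{Isom}(M)$ that contains $N_G$.*

## 5. Proofs of Theorem 1 and Corollary 3

Let $M$ be an expanding soliton with $G=\operatorname{Isom}(M)$ cocompact. Choose a minimal parabolic subalgebra of the semisimple algebra $\mathfrak g/\mathfrak r$, with Langlands decomposition $\mathfrak m+\mathfrak a+\mathfrak u$. Let $\mathfrak p\subset\mathfrak g$ be its preimage, and let $G_1$ be the normaliser of $\mathfrak p$ in $G$.

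The group $G_1$ has Lie algebra $\mathfrak p$ and contains $N_G$. The quotient $G/G_1$ is the compact manifold of minimal parabolic subalgebras. By (∗), Proposition 7 applies to $G_1$ and gives
$$M=M(P,h),\qquad G_1=N\rtimes Q.$$
The algebra $\mathfrak q\cong\mathfrak p/\mathfrak n$ is reductive, and its semisimple part is isomorphic to the compact algebra $[\mathfrak m,\mathfrak m]$. By (A1), $Q$ acts on the centre $\mathfrak z$ of $\mathfrak q$ through a finite group. So $\operatorname{Ad}(Q)\subset GL(\mathfrak q)$ is compact. Let $\{Z_a\}$ be an orthonormal basis of $\mathfrak q$ for an invariant inner product.

**Step 1: the fields in $\mathfrak q$ are parallel on $P$.** For $Z\in\mathfrak q$, put $E_Z=\operatorname{ad}Z|_{\mathfrak n}$. The Killing equation gives $L_Z=\frac12(E_Z+E_Z^*)$, where the adjoint is taken with respect to $h_p$.

The function $\sum_a|E_{Z_a}|_h^2$ on $P$ is $Q$-invariant. As $h$ is harmonic, its Laplacian is $4\sum_{a,i}|[L_{e_i},E_{Z_a}]|^2$ for an orthonormal frame $\{e_i\}$ of $P$. The maximum principle gives $[L_\xi,E_Z]=0$ for all $\xi\in TP$ and $Z\in\mathfrak q$.

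It follows that $\xi(E_Z^*)=2[E_Z^*,L_\xi]=0$. So $L_Z$ is a constant endomorphism, symmetric for every $h_p$, and the $L_Z$ commute with each other. The function $\psi_Z=\ell_{L_Z}\circ h$ satisfies
$$d\psi_Z=h^*g_{\rm sym}(Z,\cdot)=\operatorname{Ric}_P(Z,\cdot)+Z^\flat.\tag{11}$$

A Killing field on $P$ satisfies $d^*dZ^\flat=2\operatorname{Ric}_P(Z,\cdot)$. Applying $d$ to (11) shows that $\omega_a=dZ_a^\flat$ satisfies $dd^*\omega_a+2\omega_a=0$. Therefore
$$\sum_a\big(|d^*\omega_a|^2+2|\omega_a|^2\big)=\sum_a\big(|d^*\omega_a|^2-\langle dd^*\omega_a,\omega_a\rangle\big)=\operatorname{div}_PW.$$
Here $W$ is, up to sign, the sum of the contractions of $\omega_a$ with $d^*\omega_a$, so it is $Q$-invariant.

The horizontal lift of $W$ is $G_1$-invariant, and its divergence for the weight $\log v$ is $\operatorname{div}_PW$. Lemma 4 forces $\omega_a=0$. So each $Z|_P$ is parallel, and (11) becomes $Z=\nabla\psi_Z$. The functions $\psi_Z$ have zero Hessian, and hence split $P$ isometrically as
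$$P=\mathbb R^k\times P',$$
with $T\mathbb R^k$ spanned by $\mathfrak q$.

**Step 2: the orbits.** The leaf $P$ is totally geodesic. So the tangential part $\tau(U)$ along $P$ of any $U\in\mathfrak g$ is a Killing field of $P$. We have $\tau(\mathfrak n)=0$, and $\tau[Z,U]=[Z,\tau U]$ for $Z\in\mathfrak q$.

If $Z$ is parallel and $K$ is Killing, then $[Z,[Z,K]]=\nabla^2_{Z,Z}K=\pm R(Z,K)Z=0$. Hence $\tau\circ(\operatorname{ad}Z)^2=0$ for every $Z\in\mathfrak q$.

The image of $\mathfrak n$ in $\mathfrak m+\mathfrak a+\mathfrak u$ is a nilpotent ideal, so it lies in $\mathfrak u$. We can therefore choose $Z\in\mathfrak q$ whose image is congruent modulo $\mathfrak u$ to a regular element of $\mathfrak a$. Then $\operatorname{ad}Z$ is invertible on $\mathfrak g/\mathfrak p$. So $\mathfrak g=\mathfrak p+(\operatorname{ad}Z)^2\mathfrak g$, and $\tau(\mathfrak g)=\tau(\mathfrak q)$.

Thus every Killing field of $M$ is tangent to the submanifolds $\mathbb R^k\times\{p'\}\times N$ at points of $P$. Translating by $N$, the same holds everywhere. Since $\mathfrak q+\mathfrak n$ spans their tangent spaces, these submanifolds are the orbits of $\operatorname{Isom}_0(M)$.

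Along $\mathbb R^k$, the $L_Z$ are constant commuting symmetric derivations of a nilsoliton, and $|Z|^2=\operatorname{tr}L_Z^2$ by (11). Each orbit is therefore a solvsoliton $\mathbb R^k\ltimes N$ as constructed in [La2, §4].

**Step 3: the discrete group.** Let $Q_1$ be the kernel of $\operatorname{Ad}:Q\to GL(\mathfrak q)$. It is cocompact in $Q$, has Lie algebra $\mathfrak z$, and acts on $\mathbb R^k$ by translations. Parallel fields commute, so $[\mathfrak q,\mathfrak q]$ vanishes on $P$. Hence $\mathfrak z$ induces all translations.

Let $T_1$ be the identity component of the kernel of the action of $Q_1$ on $P$. It is a torus, central in $Q_1$. It acts faithfully on $\mathfrak n$, because an isometry is determined by its value and differential at one point.

Choose $m=\dim T_1$ linearly independent weights of $T_1$ on $\mathfrak n\otimes\mathbb C$. The group $Q_1$ preserves the corresponding weight spaces. On each of them, $\det/|\det|$ is a character $Q_1\to S^1$ that restricts on $T_1$ to a positive power of the weight. Together with the translations, these characters give a homomorphism
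$$Q_1\to\mathbb R^k/\mathbb Z^k\times(S^1)^m$$
whose differential is an isomorphism. Its kernel $\Gamma$ is discrete and cocompact in $Q$, so it acts properly and cocompactly on $P$. This proves Theorem 1. ∎

*Proof of Corollary 3.* (a) Here $P'=M/\operatorname{Isom}_0(M)$ is compact. The $\mathbb R^k$-directions contribute nothing to $\operatorname{div}L$, so $h$ is harmonic on each copy of $P'$. A harmonic map from a closed manifold to the Hadamard manifold $\mathcal M$ is constant. Hence $P'$ splits off isometrically and $\operatorname{Ric}_{P'}=-g_{P'}$.

(b) We have $N\neq1$. Otherwise (11) would give $k=0$, and $\operatorname{Isom}_0(M)$ would be trivial. As $M$ is Einstein, $X_h$ is Killing. This means that $\operatorname{Hess}_P\log v=0$ and $L_{\nabla\log v}=D$. In particular, $|\nabla\log v|^2=\operatorname{tr}D>0$.

So $P=\mathbb R\times P''$, where $P''$ is a level set of $v$, and $g$ has the stated form. The harmonic-Einstein equations restrict to $h''=h|_{P''}$. The group $\Gamma$ acts on $\mathbb R$ by translations and on $P''$ cocompactly. Composing each $\rho(\gamma)$ with the automorphism $e^{sD}$ that makes its determinant $\pm1$ turns $h''$ into an equivariant map. Hence $M(P'',h'')$ has cocompact isometry group. ∎

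## 6. Proof of Theorem 2

The difficulty is that $X$ is not assumed to normalise the given nilpotent group.

**Lemma 8.** *If $H$ is a closed cocompact subgroup of a Lie group $G$, then the nilradical of $G$ normalises $\mathfrak h$.*

*Proof.* The $G$-orbit of $\mathfrak h$ in $\mathbb P(\Lambda^{\dim\mathfrak h}\mathfrak g)$ is compact, and the nilradical acts unipotently. The orbit of a point under a unipotent one-parameter group converges to a fixed point. Induction along a complete flag of ideals of the nilradical therefore gives a point of the $G$-orbit fixed by the whole nilradical. Being normal, the nilradical fixes every point of that orbit. ∎

The pullback $\tilde M\to\tilde B$ is a principal $N$-bundle. The deck group $\Gamma=\pi_1(B)$ preserves $X$ and normalises $N$, acting on it by $\rho$. The group $H=N\Gamma$ has identity component $N$ and acts properly and cocompactly. So it is closed and cocompact in $G=\operatorname{Isom}(\tilde M)$.

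By Lemma 8, $\mathfrak n+\mathfrak n_G$ is a sum of two of its nilpotent ideals, hence nilpotent. Let $\mathfrak n'$ be a maximal $H$-invariant nilpotent subalgebra of $\mathfrak g$ containing it. Let $N'$ be the corresponding connected group and $G'$ its normaliser in $G$. By maximality:

**(∗∗)** *Every closed subgroup of $G'$ containing $HN'$ has nilradical $N'$.*

By (∗) and Proposition 7, $\tilde M=P\times N'$ and $G'=N'\rtimes Q$. Let $X'=X_{G'}$, and let $D$ be the associated derivation. Write $X=X'+Z$ with $Z\in\mathfrak g$.

**Step 1: $Z\in\mathfrak g'$.** Decompose $\mathfrak g=\mathfrak g_-\oplus\mathfrak g_0\oplus\mathfrak g_+$ according to the signs of the real parts of the eigenvalues of the derivation $\operatorname{ad}X'$. The subalgebra $\mathfrak g_+$ is nilpotent and contains $\mathfrak n'$ by (5). It is invariant under $Q$ and $N'$, hence under $H$. So $\mathfrak g_+=\mathfrak n'$, and consequently $\mathfrak g_0+\mathfrak g_+\subset\mathfrak g'$.

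By (5), $[X_G,\mathfrak g]\subset\mathfrak n_G\subset\mathfrak n'$. So the Killing field $Z'=X'-X_G$ lies in $\mathfrak g'$ and acts on $\mathfrak g/\mathfrak g'$ as $X'$ does. Thus $e^{t\operatorname{ad}Z'}\to0$ on $\mathfrak g/\mathfrak g'$ as $t\to\infty$.

For $\gamma\in\Gamma$ we have $\gamma_*Z-Z=X'-\gamma_*X'\in\mathfrak n'$. So $\Gamma$ fixes the class of $Z$ in $\mathfrak g/\mathfrak g'$. Suppose that this class is nonzero.

The $G'$-submodules $(\operatorname{ad}\mathfrak n')^j(\mathfrak g/\mathfrak g')$ decrease to zero. So the class of $Z$ gives a nonzero $\Gamma$-fixed vector in one of the successive quotients. Since $N'$ acts trivially there, this vector is fixed by $H$, and its $G'$-orbit is compact. But $e^{t\operatorname{ad}Z'}$ drives it to zero, a contradiction.

**Step 2: $N'=N$.** The group $G'$ acts on the leaf space $N'$, and hence affinely on the vector space $V=N'/[N',N']$. Let $\lambda(\varphi)$ be the linear part of $\varphi\in G'$. It is induced by $\operatorname{Ad}\varphi$ and commutes with $D$.

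Write $e^{tE}$ for the linear part of the flow of $Z$. Then $X$ projects to a $\Gamma$-invariant affine vector field on $V$ with linear part $E-D$. Let $V_0$ be the generalised kernel of $E-D$, and let $V_1$ be the image of $N$ in $V$. Both are $\lambda(H)$-invariant.

The induced vector field on $V/V_0$ has a unique zero, which $\Gamma$ fixes. So $H$ fixes a point of $V/(V_0+V_1)$. The closed group
$$G''=\{\varphi\in G':\lambda(\varphi)(V_0+V_1)=V_0+V_1\}$$
contains $HN'$ and acts transitively on this quotient. As $G''/H$ is compact, the quotient is compact. Hence $V=V_0+V_1$.

On $V_0$, the operator $E-D$ is nilpotent and commutes with $D$, so $E$ has positive eigenvalues there. Write the time $-j$ flow of $Z$ as $k_j\gamma_j$, with $\gamma_j\in H$ and $k_j$ in a fixed compact subset of $G'$. Then
$$\lambda(\gamma_j)|_{V_0}=\lambda(k_j)^{-1}e^{-jE}|_{V_0}\longrightarrow0.$$
So some $\gamma\in H$ has all its eigenvalues on $V/V_1$ in the open unit disc.

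By Lemma 8, $\mathfrak n$ is an ideal of $\mathfrak n'$, and $V/V_1$ is the abelianisation of the nilpotent algebra $\mathfrak n'/\mathfrak n$. If $\mathfrak n'\ne\mathfrak n$, it follows that
$$\big|\det\operatorname{Ad}\gamma|_{\mathfrak n'/\mathfrak n}\big|<1.\tag{12}$$

Let $G_2$ be the normaliser of $N$ in $G'$. It contains $HN'$, so (∗∗) and (A1) give $|\det\operatorname{Ad}\gamma|=1$ on $\mathfrak g_2/\mathfrak n'$. The group $G_2/N$ has the discrete cocompact subgroup $H/N$, so it is unimodular. Hence $|\det\operatorname{Ad}\gamma|=1$ on $\mathfrak g_2/\mathfrak n$ as well. This contradicts (12), so $N'=N$.

**Step 3: $\Gamma$ preserves a leaf.** The field $Y=X-\nabla\log v=Z-X_D$ normalises $G'$, is $\Gamma$-invariant, and satisfies $\mathcal L_Yg=-2\beta$. As in Step 3 of Proposition 7, its flow $\eta_t$ on $M$ permutes the fibres, preserves horizontal curves and their lengths, and satisfies (9).

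The space of continuous sections of $M\to B$ is nonempty, since $N$ is contractible. It is complete for the metric $\sup_Bd^{\mathcal V}$, and $\eta_1$ acts on it as a contraction. The image $\Sigma$ of the fixed section is compact and satisfies $\eta_1\Sigma=\Sigma$.

Suppose that a horizontal curve of length $l$ joins a point of $\Sigma$ to $q$. The points $\eta_{-j}q$, for $j\in\mathbb N$, stay within distance $l$ of $\Sigma$. They lie in a compact set, so their fibre distances to $\Sigma$ are bounded. By (9), $q\in\Sigma$.

Thus $\Sigma$ is horizontal, and its preimage in $\tilde M$ is a $\Gamma$-invariant leaf. Take this leaf as $P\cong\tilde B$ in Proposition 7. Then $\Gamma\subset Q$, so $M=\tilde B\times_\rho N$ and the pair is $\rho$-equivariant. The soliton field $X_h$ descends to $M$, where it differs from $X$ by a Killing field.

If $|\det\rho|=1$, the harmonic function $\log v$ descends to $B$ and is constant. Then $X_h=-X_D$ is vertical and acts on the fibres by automorphisms, so the soliton is affine. ∎

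## 7. Solitons with non-unimodular monodromy

**Proposition 9.** *Let $B$ be a closed Riemann surface of genus at least two, and let $\omega\neq0$ be a holomorphic one-form. Write $\omega=du_1+i\,du_2$ on $\tilde B$. There is a conformal metric $g_B$ such that*
$$g=g_B+e^{2u_1}dx^2+e^{2u_2}dy^2$$
*defines an invariant expanding soliton on a flat $\mathbb R^2$-bundle over $B$. It is neither locally homogeneous nor locally isometric to an affine soliton.*

*Proof.* Take $N=\mathbb R^2$, $D=\mathrm{Id}$ and $h=\operatorname{diag}(e^{2u_1},e^{2u_2})$. This map is harmonic for every conformal metric. It is equivariant for
$$\rho(\gamma)=\operatorname{diag}\big(e^{-\operatorname{Re}\int_\gamma\omega},\,e^{-\operatorname{Im}\int_\gamma\omega}\big).$$
Let $g_0$ be the conformal metric of curvature $-1$. Then $h^*g_{\rm sym}=du_1^2+du_2^2=\nu g_0$ for a function $\nu\ge0$ on $B$. For $g_B=e^{2w}g_0$, the remaining equation is
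$$\Delta_{g_0}w=e^{2w}-1-\nu.$$
Zero is a subsolution and a large constant is a supersolution, so a smooth solution exists.

By (2), $\operatorname{scal}=-2-|du_1+du_2|^2$. This equals $-2$ exactly over the zeros of $\omega$, which form a nonempty finite set. So the scalar curvature is not constant. Locally homogeneous metrics have constant scalar curvature, and so do affine solitons, by Theorem 2 and (2). ∎

By contrast, the four-dimensional solitons obtained in [LT, §5] over a surface of genus two are all locally homogeneous.
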